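\documentclass[fleqn,12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\da}{\delta}
\newcommand{\ea}{\epsilon}
\newcommand{\sa}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\pl}{\partial}
\newcommand{\ti}{\tilde}
\newcommand{\ef}{\eqref}
\newcommand{\pf}{\noindent{\bf Proof}. }

\begin{document}
\begin{center}
{\large\bf Asymptotics to All Orders around Barenblatt Solutions for the Vacuum
Free Boundary Problem of Compressible Euler Equations with Damping and Large Data}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the one-dimensional compressible Euler equations with damping for every
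adiabatic exponent $\ga>1$ and arbitrary bounded, compactly supported data. For
every entropy solution, the particle paths, including both vacuum boundaries, are
shown to have a uniform asymptotic expansion to all orders around the Barenblatt
flow. The density and velocity have the corresponding expansions in integral norms,
and also in the supremum norm if the solution is classical. After a shift of the
center of mass, the $L^1$ distance to the Barenblatt solution is asymptotic to an
explicit positive multiple of $t^{-1}\ln t$. No smallness or regularity of the data
is assumed. The proof combines relative energy estimates in the mass variable, a
nonlinear Poincar\'e inequality, and a maximum principle with barriers built from
the solution.
\end{abstract}

\section{Introduction}
This paper determines the large time behavior of a finite mass of gas that expands
into vacuum under friction:
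\begin{equation}\label{euler}
\begin{split}
&\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=-\rho u
\qquad {\rm in}\ \ \mathbb R\times(0,\infty),\\
&(\rho,u)=(\rho_0,u_0)\qquad {\rm at}\ \ t=0.
\end{split}
\end{equation}
Here $\rho$, $u$ and $p=\rho^\ga$, $\ga>1$, are the density, velocity and pressure.
Our only assumptions on the data are
\begin{equation}\label{data}
\rho_0,u_0\in L^\infty,\qquad \rho_0\ge0\ \hbox{has compact support},\qquad
M:=\int\rho_0\,dx>0.
\end{equation}
The vacuum boundaries $x_-(t)<x_+(t)$ are the extreme points of the support of
$\rho(\cdot,t)$. We write
$$\al=\frac1{\ga-1},\qquad \theta=\frac{\ga-1}2,\qquad \ka=\frac1{\ga+1},\qquad
x_\infty=\frac1M\int(x+u_0)\rho_0\,dx .$$
By \ef{euler}, the center of mass tends to $x_\infty$ exponentially fast.

If inertia is neglected, \ef{euler} reduces to the porous media equation
$\rho_t=(\rho^\ga)_{xx}$. Its Barenblatt solution \cite{Ba} is
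\begin{equation}\label{bar}
\bar\rho(x,t)=t^{-\ka}\vs_+^\al(xt^{-\ka}),\qquad \vs(y)=A-By^2,\qquad
B=\frac{\theta\ka}{\ga},
\end{equation}
where $A$ is chosen so that the mass is $M$. The boundaries are $\pm Rt^\ka$, with
$R=\sqrt{A/B}$. They are physical vacuum boundaries: the square of the sound speed
vanishes on them with a finite nonzero slope. Liu \cite{Liu} found solutions of
\ef{euler} with velocity linear in $x$ that approach \ef{bar} with an error
$O(t^{-1}\ln t)$. He asked whether general solutions are also equivalent to \ef{bar}
in large time.

There are two groups of answers. For small smooth perturbations of \ef{bar}, Luo
and Zeng \cite{LZ} constructed global smooth solutions and proved that
$x_\pm(t)\mp Rt^\ka=O(1)$. Along particle paths, they obtained a relative error
$O(t^{-\ka})$ for the density and an error $O(t^{-1})$ for the velocity. Zeng
\cite{Z2} identified the shift $x_\infty$ and improved these three estimates by the
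factor $(\ln t)^{-q}$, for any $q$.

Large data may produce shocks, so one has to use entropy solutions. For these,
convergence in integral norms was proved in \cite{HMP,HPW}. The $L^1$ rate is
$t^{-\ka/4+\ea}$ in \cite{HPW} for $1<\ga<3$, $t^{-\ka^2+\ea}$ in \cite{GH} for
$\ga\ge2$, and $t^{-\ga\ka^2/2+\ea}$ in \cite{LX} for $\ga\ge2$ or $\ga<9/7$. These
works do not require compact support. As stressed in \cite{LZ,Z2,Z3}, they give no
information on the vacuum boundaries.

We show that the boundaries of every entropy solution can be followed to any
algebraic accuracy. The first terms of the expansion are
\begin{equation}\label{front}
x_\pm(t)=x_\infty\pm Rt^\ka\Big(1+\frac{\ga}{(\ga+1)^2}\frac{\ln t}{t}+\frac kt\Big)
+O(t^{\ka-3/2}),
\end{equation}
where the constant $k$ depends on the solution. Thus the rate of Liu's examples is
the exact rate for all solutions. We also find the exact $L^1$ rates, which are
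$t^{-1}\ln t$ after the shift and $t^{-\ka}$ without it when $x_\infty\ne0$. These
rates improve those of \cite{LZ,Z2} for small smooth solutions as well.

The main difficulty is that no derivative of the solution is controlled, while an
integral estimate cannot see a small amount of gas running ahead of the bulk. We
compare the solution with an ansatz at points having the same mass on their left.
An exponentially weighted energy estimate and a first barrier confine the gas. This
gives a Poincar\'e inequality which reduces decay at any algebraic rate to the decay
of finitely many moments. We remove the moments one after another by adjusting the
ansatz. The relative energy then decays faster than any prescribed power of $t$, so
we can afford the polynomial losses in passing to pointwise estimates.

Several ingredients come from earlier work. The reference interval, the multipliers
of the basic energy estimate and the use of the sign of the expansion rate are those
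of \cite{LZ}. We put them in the relative entropy framework of Dafermos and DiPerna
\cite{Da,Di}. Energy and quadratic transport distance were combined for damped Euler
equations by Carrillo, Choi and Tse \cite{CCT}. Our maximum principle rests on the
entropies of Lions, Perthame and Tadmor \cite{LPT}. Modifying a Riemann invariant by
a primitive of the energy is an idea used by Tsuge \cite{Ts}, and one-sided pointwise
estimates for entropy solutions with $\ga=3$ were obtained by Golding \cite{Go}.

We end with some related results. The local theory of the physical vacuum in one
dimension is due to Jang and Masmoudi \cite{JM} and Coutand and Shkoller \cite{CS}.
Zeng extended the small data theorem of \cite{LZ} to spherically symmetric motions
\cite{Z1} and to general motions in two and three dimensions \cite{Z3}. For the
porous media equation itself, the asymptotics of the interfaces were found by
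V\'azquez \cite{Va}, and higher-order expansions by Angenent \cite{An}.

\section{Reformulation of the problem and main results}
\subsection{Entropy solutions and Lagrangian variables}
The sound speed and the Riemann invariants are
$$c=\sqrt\ga\,\rho^\theta=\theta\sa,\qquad w=u+\sa,\qquad z=u-\sa .$$
Let $\omega$ be the probability measure on $(-1,1)$ proportional to
$(1-s^2)^{\al-1/2}ds$. With $\xi=u+\sa s$, the weak entropy pairs of \cite{LPT} are
$$\mathsf e_G=\rho\int G(\xi)\,d\omega,\qquad
\mathsf q_G=\rho\int(u+cs)G(\xi)\,d\omega .$$
An {\it entropy solution} is a distributional solution of \ef{euler}, with
$\rho\ge0$ and $\rho,u\in L^\infty(\mathbb R\times(0,\infty))$, such that for every
convex $G\in C^2(\mathbb R)$,
\begin{equation}\label{entropy}
\pl_t\mathsf e_G+\pl_x\mathsf q_G+\rho u\int G'(\xi)\,d\omega\le0
\qquad{\rm in}\ \ \mathcal D'(\mathbb R\times(0,\infty)).
\end{equation}
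We set $u=0$ where $\rho=0$. This is the usual class of global solutions given by
compensated compactness. See \cite{DCL,HP,LPS,LPT} for the existence theory and
\cite{HPW} for the uniformity of the bounds in time. We do not use uniqueness or any
particular construction.

Since $u$ is bounded, the support of $\rho$ spreads at finite speed. The function
$m(x,t)=\int_{-\infty}^x\rho\,dx'$ is Lipschitz, with $m_t=-\rho u$, and it defines
$\rho(\cdot,t)$ for every $t$. Put $\mathcal I=(-R,R)$ and $d\mu=\vs^\al dy$. Define
the label $Y(x,t)\in[-R,R]$ and the particle path $\eta(y,t)$ by
$$\mu([-R,Y(x,t)])=m(x,t),\qquad \eta(y,t)=\min\{x\ge x_-(t):\ Y(x,t)=y\}.$$
Then $\eta(\cdot,t)$ is increasing, it carries $\mu$ to $\rho\,dx$, and
$\eta(\pm R,t)=x_\pm(t)$. For a smooth solution, $\eta$ is the Lagrangian map of
\cite{LZ}, and it solves
$$\mathcal N[\eta]:=\eta_{tt}+\eta_t+\vs^{-\al}\big(\vs^{\al+1}\eta_y^{-\ga}\big)_y=0.$$

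\subsection{Ansatz}
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of
$L^2(\mu)$, and let $\pi_0,\pi_1,\dots$ be its orthonormal polynomials. Since
$(\vs^{\al+1})'=-\ka y\vs^\al$, the symmetric operator
$\mathcal L=-\ga\vs^{-\al}\pl_y\vs^{\al+1}\pl_y$ does not raise the degree of a
polynomial. Comparing leading coefficients gives
$$\mathcal L\pi_j=\ell_j\pi_j,\qquad \ell_j=\nu_j-\ka,\qquad
\nu_j=\ka(j+1)(1+\theta j).$$
In particular, $\ell_0=0$, $\nu_1=1$ and $\nu_2=3\ga\ka>3/2$. Let $\Sigma$ be the
locally finite set of nonempty finite sums of $\nu_1,\nu_2,\dots$, with repetitions
allowed.

We show in the Appendix that for each real sequence ${\bf k}=(k_j)_{j\ge1}$ there are
unique polynomials $P_\nu(y,\tau)$, $\nu\in\Sigma$, such that
$\langle P_{\nu_j}(\cdot,0),\pi_j\rangle=k_j$ and the functions
\begin{equation}\label{ansatz}
\eta_N(y,t)=x_\infty+t^\ka\Big(y+\sum_{\nu\in\Sigma,\ \nu\le N}t^{-\nu}P_\nu(y,\ln t)\Big)
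\end{equation}
satisfy, for every $N\ge0$ and large $t$,
\begin{equation}\label{residual}
\sup_{\mathcal I}|\mathcal N[\eta_N]|\le Ct^{\ka-1-N}.
\end{equation}
The first polynomial is $P_1=\ga\ka^2y\tau+k_1\pi_1$. Moreover, if $k_j'=k_j$ whenever
$\ell_j<b$, and $N\ge b+2$, then the corresponding functions satisfy
\begin{equation}\label{change}
\eta_N'-\eta_N=\sum_{b\le\ell_j<b+1}(k_j'-k_j)t^{-\ell_j}\pi_j+O(t^{-b-1}\ln^Ct).
\end{equation}

Given $\ti\eta=\eta_N$, we define for large $t$
$$\ti\rho=\vs^\al/\ti\eta_y,\qquad \ti u=\ti\eta_t,$$
and let $\ti p,\ti\sa,\ti w,\ti z$ be the associated quantities. {\it As functions of
$(x,t)$, they are always evaluated at $y=Y(x,t)$.}

\subsection{Main results}
\begin{thm}\label{main}
Let $\ga>1$, and let $(\rho,u)$ be an entropy solution with data satisfying
\ef{data}. There is a unique sequence ${\bf k}$ with the following property. For
every $n>0$ and every sufficiently large $N$, there are $C$ and $t_0$ such that
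\begin{align}
&\sup_{|y|\le R}|\eta(y,t)-\eta_N(y,t)|\le Ct^{-n}&&\hbox{for all }t\ge t_0,\label{m1}\\
&\int\big(|\rho-\ti\rho|+\rho|u-\ti u|^2\big)dx\le Ct^{-n}&&\hbox{for a.e. }t\ge t_0,\label{m2}\\
&|u-\ti u|+\sa-\ti\sa\le Ct^{-n}&&\hbox{a.e. in }\{\rho>0,\ t\ge t_0\}.\label{m3}
\end{align}
\end{thm}

Taking $y=\pm R$ in \ef{m1} gives the full expansion of the vacuum boundaries. The
first terms of \ef{ansatz} give the following comparison with the Barenblatt solution.

\begin{thm}\label{sharp}
Under the assumptions of Theorem \ref{main}, there is a constant $k$ such that, with
$\lambda(t)=t^\ka(1+\ga\ka^2t^{-1}\ln t+kt^{-1})$, we have as $t\to\infty$
\begin{align}
&\eta(y,t)=x_\infty+\lambda(t)y+O(t^{\ka-3/2})\quad\hbox{uniformly for }|y|\le R,\label{s1}\\
&\rho^{\ga-1}\le\lambda^{1-\ga}\big(\vs_+((x-x_\infty)/\lambda)+Ct^{-3/2}\big)
\quad\hbox{a.e.},\label{s2}\\
&\|\rho(\cdot+x_\infty,t)-\bar\rho(\cdot,t)\|_{L^1}
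=\big(\ga\ka^2\|(y\vs^\al)'\|_{L^1(\mathcal I)}+o(1)\big)\,t^{-1}\ln t,\label{s3}\\
&\|\rho(\cdot,t)-\bar\rho(\cdot,t)\|_{L^1}=\big(2A^\al|x_\infty|+o(1)\big)\,t^{-\ka}.\label{s4}
\end{align}
In particular, \ef{front} holds.
\end{thm}

For classical solutions of any size, \ef{m3} becomes two-sided.

\begin{thm}\label{classical}
{\rm (i)} Suppose in addition that, for large $t$, the solution is $C^1$ with
$\rho>0$ in $\{x_-(t)<x<x_+(t)\}$. Then, for every $n$ and all large $N$ and $t$,
$$|u-\ti u|+|\sa-\ti\sa|\le Ct^{-n}\qquad\hbox{for all }x\in(x_-(t),x_+(t)).$$
{\rm (ii)} For the solutions of \cite[Theorem 2.1]{LZ}, \ef{m1} also holds for the
derivatives $\pl_y$, $\pl_t$ and $\pl_t^2$ of $\eta-\eta_N$. In particular, uniformly
in $\mathcal I$,
$$\rho(\eta(y,t),t)=\frac{\vs^\al(y)}{\lambda(t)}\big(1+O(t^{-3/2})\big),\qquad
u(\eta(y,t),t)=\lambda'(t)y+O(t^{\ka-5/2}).$$
\end{thm}

\begin{rmk}{\rm
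For solutions with shocks, \ef{m2} and \ef{m3} give two-sided pointwise bounds of any
algebraic order outside a set whose length is small to any algebraic order. We do not
prove a lower bound for the density on that set, so Theorem \ref{classical}(i) remains
open for such solutions. Replacing $t$ by $1+t$ in \ef{bar}, as in \cite{LZ}, does not
affect \ef{s3} or \ef{s4}.}
\end{rmk}

\section{Proof of Theorem \ref{main}}
After a translation we may assume that $x_\infty=0$. Section 3.1 contains the relative
energy inequality and the maximum principle. In Section 3.2 we confine the gas and
reduce the decay of the energy to that of moments. Section 3.3 determines ${\bf k}$,
and Section 3.4 gives the pointwise bounds.

Constants may depend on the solution, the ansatz and fixed exponents, but never on
$t$, $T$ or $\da$. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also
$b\lesssim a$. Unmarked integrals are over $x\in\mathbb R$. Differential inequalities
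in $t$ are meant in distributions, and bounds involving the energy hold for a.e.\ $t$.
The reflection $(x,u,y)\mapsto(-x,-u,-y)$ preserves the classes of solutions and of
functions \ef{ansatz}, and it exchanges $w$ and $-z$.

\subsection{Preliminaries}
The function $Y$ is continuous and monotone in $x$. It is locally Lipschitz in
$\{|Y|<R\}$, where $Y_x=\rho/\vs^\al(Y)$. Truncating at $\pm(R-\ea)$ and using
$\int Y_x\le2R$, we find that $Y\in W^{1,1}_{\rm loc}$ and
$$D_tY=0,\qquad D_t:=\pl_t+u\pl_x.$$
All densities and fluxes below are bounded. By mollification, $C^1$ functions of
$(x,Y,t)$ may therefore be used as multipliers.

Let $\ti\eta=\eta_N$ for any ${\bf k}$ and $N$. For large $t$ we have
$\ti\eta_y\sim t^\ka$ and $g:=\ti\eta_{yt}/\ti\eta_y>0$. Set
$$\phi=x-\ti\eta,\qquad v=u-\ti u,\qquad r=\ti\eta_yY_x,\qquad f=\mathcal N[\ti\eta].$$
Thus $r=\rho/\ti\rho$ for $x_-<x<x_+$, while $\rho=\ti\rho=r=0$ for other $x$. We also
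write $\phi$ for the function $\eta-\ti\eta$ of $y$, so that
$\|\phi\|^2=\int\rho\phi^2$. The chain rule gives
\begin{equation}\label{rules}
\begin{split}
&D_t\phi=v,\qquad \phi_x=1-r,\qquad \ti u_x=gr,\qquad
\rho D_t\ti u+\ti p_x=\rho(f-\ti u),\\
&D_t\ti p=-\ga g\ti p,\qquad D_t\ti\rho^{\ga-1}=-(\ga-1)g\ti\rho^{\ga-1}.
\end{split}
\end{equation}
Define
\begin{align*}
&h=\al\big(p-\ti p-\ga\ti\rho^{\ga-1}(\rho-\ti\rho)\big),\qquad
E=\tfrac12\rho v^2+h,\qquad F=uE+(p-\ti p)v,\\
&S=(p-\ti p)(r-1),\qquad q=S+(\ga-1)h=(p-\ti p)r+\ga\ti p(1-r).
\end{align*}
We have $S-h=\ti p\,r(r^\ga-\al\ga r^{\ga-1}+\al)$, and the last factor has its
minimum, zero, at $r=1$. Also $|r^\ga-1|\ge|r-1|$. Hence
\begin{equation}\label{order}
0\le h\le S\le q\le\ga S,\qquad \ti p\,\phi_x^2\le S .
\end{equation}

\begin{lem}\label{identities}
In the sense of distributions,
\begin{align}
&(\rho v)_t+(\rho uv+p-\ti p)_x+\rho v=-\rho f,\label{mom}\\
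&E_t+F_x+\rho v^2+gq\le-\rho fv.\label{en}
\end{align}
For a smooth convex function $\Phi$, evaluated with its derivatives at $\phi$,
\begin{align}
&\frac d{dt}\int\rho(\Phi+\Phi'v)+\int\Phi''S=\int\rho(\Phi''v^2-\Phi'f),\label{w1}\\
&\frac d{dt}\int\Phi''E+\int\Phi''\rho v^2\le\int\Phi'''v(E-S)-\int\Phi''\rho fv.\label{w2}
\end{align}
\end{lem}
\pf Equation \ef{mom} follows from \ef{euler} and \ef{rules}. For $G=\xi^2/2$,
\ef{entropy} reads $\mathsf e_t+(u(\mathsf e+p))_x\le-\rho u^2$, where
$\mathsf e=\frac12\rho u^2+\al p$. With $\psi=\frac12\ti u^2-\al\ga\ti\rho^{\ga-1}$,
$$E=\mathsf e-\ti u\rho u+\psi\rho+\ti p,\qquad
F=u(\mathsf e+p)-\ti u(\rho u^2+p)+\psi\rho u+\ti p\ti u .$$
The product rule and \ef{rules} yield
$$E_t+F_x\le-\rho uv-v(\rho D_t\ti u+\ti p_x)-g\big[(p-\ti p)r+\ga\ti p(1-r)\big],$$
which is \ef{en}. To obtain \ef{w1}, multiply the continuity equation by $\Phi(\phi)$
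and \ef{mom} by $\Phi'(\phi)$. To obtain \ef{w2}, multiply \ef{en} by $\Phi''(\phi)$
and drop the term containing $gq\ge0$. In both cases use $D_t\phi=v$ and
$(p-\ti p)\phi_x=-S$. $\Box$

\medskip
From now on, pointwise inequalities involving $w$ or $z$ are meant a.e.\ in
$\{\rho>0\}$.

\begin{lem}\label{maxp}
Suppose that $W$, $W_x$ and $W^\flat$ are bounded on bounded subsets of
$\mathbb R\times(t_1,t_2)$, and that $W_t\ge W^\flat$ in distributions. Assume that
$w\le W$ for $t$ near $t_1$, and that
\begin{equation}\label{super}
W^\flat+(u+c)W_x+u\ge0\qquad\hbox{a.e. in }\{\rho>0,\ w>W\}.
\end{equation}
Then $w\le W$ for $t_1<t<t_2$.
\end{lem}
\pf Take $G(\xi)=\xi_+^3$, and first let $W$ be smooth. Multiply \ef{entropy} for
$G(\cdot-a)$ by $j_\ea(a-W)$, where $j_\ea\ge0$ is a mollifier. Integrate in $a$ and
$x$, and let $\ea\to0$. Since $G'\ge0$, this gives
$$\frac d{dt}\iint\rho\,G(\xi-W)\,d\omega dx\le
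-\iint\rho\,G'(\xi-W)\big[W^\flat+(u+cs)W_x+u\big]d\omega dx .$$
The inequality extends to the stated class by mollifying $W$ and $W^\flat$.

Put $a=w-W$. Where $\xi>W$ we have $c(1-s)=\theta(w-\xi)\le\theta a$, so the bracket
is at least $-Ca$ by \ef{super}. Since
$\omega\{1-s<\tau\}\sim\min(1,\tau)^{\al+1/2}$ for $\tau>0$, we have for $a>0$
$$a\int(\xi-W)_+^2d\omega\le a^3\omega\{\sa(1-s)<a\}
\lesssim a^3\omega\{\sa(1-s)<a/2\}\lesssim\int G(\xi-W)\,d\omega .$$
Gronwall's inequality shows that $\iint\rho\,G(\xi-W)\,d\omega dx$ stays zero. $\Box$

\medskip
For Lipschitz $W$ we take $W^\flat=W_t$. Note that $m_t+(u+c)m_x=\rho c$. The next
lemma uses this identity to control a thin layer of gas.

\begin{lem}\label{layer}
Let $0<\da<R/2$, and let $a(t)$ be Lipschitz and nondecreasing on $[t_1,t_2]$. Suppose
that $x+w\le a(t)$ where $R-2\da\le Y\le R-\da$, and, for $t$ near $t_1$, also where
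$Y\ge R-\da$. Then
$$x+w\le a(t)+C\da^{1/2}(1+t_2-t_1)\qquad\hbox{where }Y\ge R-2\da,$$
with $C$ depending only on $\ga$ and $M$.
\end{lem}
\pf Let $m_\da=\mu([-R,R-\da])$, so that $M-m_\da\sim\da^{\al+1}$. Set
$$W=a(t)-x+\sqrt{\ga\da}\,(t-t_1)+\da^{-\al}(m-m_\da)_++\Lambda(m_\da-m)_+ .$$
If $\Lambda$ is large enough, then $w\le W$ wherever $m\le m_\da$. Where $m>m_\da$,
the left side of \ef{super} equals $a'+\sqrt{\ga\da}+c(\da^{-\al}\rho-1)$. This is
nonnegative, because either $\rho\ge\da^\al$ or $c\le\sqrt{\ga\da}$. Apply Lemma
\ref{maxp}. $\Box$

\subsection{Nonlinear weighted energy estimates}
\begin{lem}\label{rough}
For $t\ge2$, we have $\|\eta-t^\ka y\|\le C$ and $\pm x_\pm(t)\le Rt^\ka+C\ln t$.
Moreover, $t^{-\ka}\eta(y,t)\to y$ uniformly on $[-R,R]$.
\end{lem}
\pf Take $\ti\eta=t^\ka y$ for $t\ge1$, so that $|f|\lesssim t^{\ka-2}$ and $v$ is
bounded. Let $\Phi=\cosh(\ea_0\phi)$, where $\ea_0\sup|v|\le1/2$. Then
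$$L:=\int\rho(\Phi+\Phi'v)+2\int\Phi''E\ge\frac12\int\rho\Phi .$$
We have $2|\Phi'''v|\le\Phi''$, and $|E-S|\le\frac12\rho v^2+S$ by \ef{order}. Adding
\ef{w1} to twice \ef{w2} therefore gives $L'\lesssim t^{\ka-2}L$. Hence
\begin{equation}\label{exp}
\int_{\mathcal I}\cosh\big(\ea_0(\eta-t^\ka y)\big)d\mu\le C .
\end{equation}
This holds for every $t\ge1$ by continuity, and it implies the first claim.

Let $T$ be large and $\da=T^{-2}$. The labels in $[R-\da,R]$ have mass
$\sim\da^{\al+1}$. By monotonicity and \ef{exp},
$\eta(R-\da,t)\le RT^\ka+C\ln T$ for $1\le t\le T$. As $w$ is bounded, Lemma
\ref{layer} applies on $[1,T]$ with the constant $a=RT^\ka+C\ln T$. It gives
$x_+(T)\le RT^\ka+C\ln T$, by the continuity of $m$. Reflection gives the bound for
$x_-$.

The monotone functions $t^{-\ka}\eta$ converge to $y$ in $L^2(\mu)$, hence locally
uniformly in $\mathcal I$. The bounds on $x_\pm$ make the convergence uniform. $\Box$

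\medskip
For a general $\ti\eta=\eta_N$, set
$$\mathcal E=\int E,\qquad \mathcal K=\int\rho v^2,\qquad \mathcal D=\int S,\qquad
a_j=\langle\phi,\pi_j\rangle .$$

\begin{lem}\label{poincare}
For each $\ea>0$ there is $J$ such that, for large $t$,
$$\|\phi\|^2\le\ea t\mathcal D+8\sum_{j\le J}a_j^2 .$$
\end{lem}
\pf Divide $\mathcal I$ into finitely many intervals of length at most $\ea'$. Let
$\Pi$ be the orthogonal projection of $L^2(\mu)$ onto the functions that are constant
on each interval. Consider one interval $(y_1,y_2)$, of mass $\mu_*$, and put
$X_i=\eta(y_i,t)$. By Lemma \ref{rough}, $X_2-X_1\le2\ea't^\ka$ for large $t$. The
Cauchy--Schwarz inequality and Fubini's theorem give
\begin{align*}
\int_{y_1}^{y_2}|\phi-\Pi\phi|^2d\mu
&=\frac1{\mu_*}\iint_{X_1<x<x'<X_2}\rho(x)\rho(x')|\phi(x)-\phi(x')|^2dxdx'\\
&\le(X_2-X_1)\int_{X_1}^{X_2}\min(m,M-m)\,\phi_x^2\,dx .
\end{align*}
Now $\min(m,M-m)\sim\vs^{\al+1}(Y)\sim t^{\ga\ka}\ti p$, and $\ka+\ga\ka=1$. Summing
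over the intervals and using \ef{order}, we get
$\|\phi-\Pi\phi\|^2\le C\ea't\mathcal D$.

Let $\Pi_J$ be the projection onto polynomials of degree at most $J$. Since $\Pi$ has
finite rank, the operator $\Pi(1-\Pi_J)$ has norm at most $1/2$ for large $J$. Thus
$$\|\phi\|\le\|\phi-\Pi\phi\|+\|\Pi_J\phi\|+\tfrac12\|\phi\|.$$
Choosing $\ea'$ small proves the lemma. $\Box$

\medskip
For $b\ge0$, we say that ${\bf k}$ {\it has order $b$} if, for $N\ge b+2$,
$$a_j=O(t^{-\beta})\qquad\hbox{for every }j\ge0\hbox{ and every }\beta<b.$$
This does not depend on the choice of $N$. By Lemma \ref{rough}, every sequence has
order $0$.

\begin{lem}\label{stability}
If ${\bf k}$ has order $b$ and $N\ge b+2$, then for every $\beta<b$,
$$\|\phi\|^2+t\mathcal E\lesssim t^{-2\beta},\qquad
\int^\infty t^{2\beta}\mathcal D\,dt<\infty .$$
\end{lem}
\pf Let $\ea=1/(4+8|\beta|)$ and
$\mathcal G=\int\rho(\frac12\phi^2+\phi v)+\ea t\mathcal E$. For large $t$,
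$$\tfrac14\|\phi\|^2+\tfrac\ea2t\mathcal E\le\mathcal G\le
\|\phi\|^2+\mathcal K+\ea t\mathcal E .$$
By \ef{w1} and \ef{w2} with $\Phi=\phi^2/2$,
$$\mathcal G'+\mathcal D+(\ea t-1)\mathcal K\le
\ea\mathcal E+\|f\|\big(\|\phi\|+\ea t\mathcal K^{1/2}\big).$$
We have $\mathcal E\le\frac12\mathcal K+\mathcal D$, and $\|f\|\lesssim t^{-1-b}$ by
\ef{residual}. Young's inequality then gives, for large $t$,
$$\mathcal G'+\frac{2\beta}t\mathcal G+\frac34\mathcal D\le
Ct^{-1}\|\phi\|^2+Ct^{-1-2b}.$$
By Lemma \ref{poincare}, the first term on the right is at most
$\frac14\mathcal D+Ct^{-1}\sum_{j\le J}a_j^2$ for some $J$. Multiply by $t^{2\beta}$
and integrate. The terms containing $a_j$ are integrable because ${\bf k}$ has order
$b>\beta$. $\Box$

\subsection{Determination of the ansatz}
\begin{prop}\label{allorders}
There is a sequence ${\bf k}$ that has order $b$ for every $b\ge0$. For this sequence,
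given any $n$, we have $\|\phi\|^2+\mathcal E+\sup|f|=O(t^{-n})$ for all large $N$.
\end{prop}
\pf Suppose that ${\bf k}$ has order $b$, and fix $N\ge b+3$. We shall modify it to
obtain a sequence of order $b+\ka$.

The continuity equation gives $a_j'=\int\rho v\pi_j(Y)$, so
$|a_j'|\le\mathcal K^{1/2}$. Multiply \ef{mom} by $\pi_j(Y)$, and use
$Y_x=r/\ti\eta_y$ and $(p-\ti p)r=q-\ga\ti p\phi_x$. This gives
$$a_j''+a_j'=\int\frac{q\,\pi_j'}{\ti\eta_y}
-\ga\int\frac{\ti p\,\pi_j'}{\ti\eta_y}\phi_x-\langle f,\pi_j\rangle .$$
The first term is $O(t^{-\ka}\mathcal D)$ by \ef{order}. After an integration by
parts, the second term equals
$$\ga\big\langle\phi,\ \vs^{-\al}(\vs^{\al+1}\ti\eta_y^{-\ga-1}\pi_j')_y\big\rangle
=-\ell_jt^{-1}a_j+O(t^{-3/2}\|\phi\|),$$
because $t^{-\ka}\ti\eta_y=1+O(t^{-1}\ln t)$ in $C^1([-R,R])$. Thus
$\hat a_j=a_j+a_j'$ satisfies
$$\hat a_j'+\frac{\ell_j}t\hat a_j=\mathcal R_j,\qquad
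|\mathcal R_j|\lesssim t^{-\ka}\mathcal D+t^{-3/2}\|\phi\|
+t^{-1}\mathcal K^{1/2}+\|f\| .$$
Since $b\ge0$ and $\ka<1/2$, Lemma \ref{stability} and \ef{residual} imply that
$$\int^\infty t^\beta|\mathcal R_j|\,dt<\infty\quad{\rm and}\quad
a_j'=O(t^{-\beta})\qquad\hbox{for every }\beta<b+\ka.$$
Integrate $(t^{\ell_j}\hat a_j)'=t^{\ell_j}\mathcal R_j$ from infinity if
$\ell_j<b+\ka$, and from a fixed time otherwise. We obtain constants $e_j$ such that
$$a_j=e_jt^{-\ell_j}+O(t^{-\beta})\qquad\hbox{for every }\beta<b+\ka,$$
where $e_j=0$ if $\ell_j\ge b+\ka$. Since ${\bf k}$ has order $b$, also $e_j=0$ if
$\ell_j<b$. Finally $e_0=0$, because both $\int\eta\,d\mu$ and $\int\ti\eta\,d\mu$
tend to $Mx_\infty=0$. By \ef{change}, the sequence $k_j'=k_j+e_j$ has order $b+\ka$.

Start from $b=0$ and repeat this step. Each $k_j$ is changed at most once, so there is
a limiting sequence. It agrees with the sequence constructed at order $b$ whenever
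$\ell_j<b$. By \ef{change} it has order $b$, for every $b$. The last assertion follows
from Lemma \ref{stability} and \ef{residual}. $\Box$

\medskip
Since $\rho$ and $\ti\rho$ are bounded, $h\gtrsim|\rho-\ti\rho|^{\max(2,\ga)}$. Both
densities vanish outside an interval of length $O(t^\ka)$. Hence \ef{m2} follows from
H\"older's inequality. By \ef{change}, at most one sequence can satisfy \ef{m1}. It
remains to prove \ef{m1} and \ef{m3}.

\subsection{Pointwise estimates}
We need a lower bound for the flux of relative energy across a forward characteristic.
For bounded $\rho\ge0$ and $\ti\rho>0$, and for $0<\da\le1$,
\begin{equation}\label{flux}
w-\ti w\ge\da\quad\Longrightarrow\quad
(u+c)E-F=cE-(p-\ti p)v\gtrsim\da^3\ti\rho^{\,\ga+\theta}.
\end{equation}
This algebraic inequality is proved in the Appendix.

Fix $n>4$. For large $T$, put
$$\da=T^{-n},\qquad \ea=\da^{1/2}T^2,\qquad n_0=5+(\al+1)(1+\ga+\theta).$$
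By Proposition \ref{allorders}, for all large $N$, independent of $T$, we have
\begin{equation}\label{tiny}
\|\phi\|^2+\mathcal E+MT\sup|f|^2\le\da^{n_0}\qquad\hbox{on }[T/4,T].
\end{equation}
Let $\Lambda=1+\sup|w|+\sup|\ti w|$ and $X_\pm(t)=\ti\eta(\pm R,t)$.

\medskip
\noindent{\bf Step 1}. We prove that
\begin{equation}\label{inner}
w\le\ti w+3\da\quad\hbox{where }|Y|\le R-\da,\qquad
|\eta-\ti\eta|\le\da T\quad\hbox{for }|y|\le R-\da,
\end{equation}
for $T/2\le t\le T$. Define
$$\mathcal H(x,t)=\da^{n_0}(1+t/T)-\int_x^\infty E(x',t)\,dx'.$$
By \ef{en}, $E_t+F_x\le\rho f^2/4$. Together with \ef{tiny}, this gives
$$0\le\mathcal H\le2\da^{n_0},\qquad \mathcal H_x=E,\qquad \mathcal H_t\ge-F .$$
Choose $\zeta(y,t)\in[0,1]$ with Lipschitz constant $O(1/\da)$, equal to $1$ if
$|y|\ge R-\da/2$ or $t\le T/3$, and equal to $0$ if $|y|\le R-\da$ and $t\ge T/2$. Set
$$W_0=(1-\zeta)(\ti w+\da)+\zeta\Lambda,\qquad W=W_0+\da^{1-n_0}\mathcal H .$$
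Where $\zeta<1$, we have $Y_x\lesssim\da^{-\al}$ and $\ti\rho\gtrsim\da^{\al+1}$. In
particular, $W_0$ has Lipschitz constant $O(\da^{-\al-1})$ in $(x,t)$.

If $w>W$, then $\zeta<1$ and $w>\ti w+\da$. Take
$W^\flat=\pl_tW_0-\da^{1-n_0}F$. By \ef{flux}, the left side of \ef{super} is at least
$$C^{-1}\da^{4-n_0+(\al+1)(\ga+\theta)}-C\da^{-\al-1}
=C^{-1}\da^{-\al-2}-C\da^{-\al-1}>0 .$$
Also $w\le W$ for $t\le T/3$. Lemma \ref{maxp} gives the first bound in \ef{inner}.

If $|y|\le R-\da$ and $\phi(y,t)>\da T$, then monotonicity of $\eta$ and
$\ti\eta_y\lesssim T^\ka$ give $\phi\ge\da$ on $(y,y+\da/2)$. Hence
$\|\phi\|^2\gtrsim\da^{\al+3}$, contrary to \ef{tiny}. The case $\phi<-\da T$ is
similar. Since $\|\phi\|$ is continuous in $t$, the second bound holds for every $t$
in the interval.

\medskip
\noindent{\bf Step 2}. We locate the vacuum boundaries. Where $\pm Y\ge R-2\da$, we
have $\ti\sa\lesssim\da^{1/2}$ and $|\ti u-X_\pm'|\lesssim\da$. By \ef{inner},
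$$x+w\le X_++X_+'+C\da^{1/2}\qquad\hbox{where }R-2\da\le Y\le R-\da.$$
By Lemma \ref{rough}, $x+w\le X_+(T/2)+C\ln T$ for $t$ near $T/2$. The function
$X_++X_+'$ is increasing for large $t$, so Lemma \ref{layer} applies on $[T/2,T]$ with
$$a(t)=\max\big\{X_+(t)+X_+'(t)+C\da^{1/2},\ X_+(T/2)+C\ln T\big\}.$$
For $t\ge2T/3$ the first entry is the larger one, since $X_+$ has grown by a multiple
of $T^\ka$. Therefore
\begin{equation}\label{outer}
x+w\le X_++X_+'+\ea\qquad\hbox{where }Y\ge R-2\da,\ \ 2T/3\le t\le T.
\end{equation}

Let $X=X_++\ea+Te^{-(t-2T/3)}$. Then $X+X'=X_++X_+'+\ea$, and $X\ge x_+$ at
$t=2T/3$. By \ef{inner}, $x>X$ implies $Y\ge R-\da$. Using $u\le w$ and \ef{outer}, we
obtain
$$\frac d{dt}\int\rho\,(x-X)_+=\int_{x>X}\rho\,(u-X')\le\int_{x>X}\rho\,(X-x)\le0 .$$
Thus $x_+\le X$, and so $x_+\le X_++2\ea$ on $[3T/4,T]$. On the other hand, \ef{inner}
gives $\eta(R-2\da,t)\ge X_+-\ea$. By monotonicity and reflection,
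\begin{equation}\label{edge}
|\eta(y,t)-X_\pm(t)|\le2\ea\qquad\hbox{for }\pm y\ge R-2\da,\ \ 3T/4\le t\le T.
\end{equation}
For these times, \ef{inner} and \ef{edge} give $\sup_y|\eta-\ti\eta|\le3\ea$, while
\ef{outer} and \ef{edge} give $w\le\ti w+4\ea$ where $Y\ge R-2\da$.

\medskip
\noindent{\bf Step 3}. We bound $w$ in the left layer. On $[3T/4,T]$, take
$$W=X_-'+\ea^{1/2}+C_1\ea^{-1/2}(x-X_-+2\ea)+C_2\ea^{-\al-1/2}m+\Lambda\zeta_0(t).$$
Here $0\le\zeta_0\le1$, $|\zeta_0'|\le1$, $\zeta_0=1$ near $3T/4$, and $\zeta_0=0$ on
$[7T/8,T]$. By \ef{edge}, $x-X_-+2\ea\ge0$ in the gas. So $w\le W$ near $t=3T/4$, and
$w>W$ implies $u-X_-'\ge\ea^{1/2}-\sa$. Where $w>W$, the left side of \ef{super} is
therefore at least
$$-C+C_1\ea^{-1/2}(\ea^{1/2}-\sa)+C_2\ea^{-\al-1/2}\theta\rho\sa ,$$
with $C$ independent of $C_1$ and $C_2$. Choose $C_1=2C$. The expression is
nonnegative if $\sa\le\ea^{1/2}/2$. Otherwise $\rho\gtrsim\ea^\al$, and it is
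nonnegative for a large fixed $C_2$. Lemma \ref{maxp} gives $w\le W$.

Where $Y\le-R+2\da$, we have $m\lesssim\da^{\al+1}\le\ea^{\al+1}$. With \ef{edge}, this
yields $w\le\ti w+C\ea^{1/2}$ there for $7T/8\le t\le T$.

\medskip
Combining the three steps and their reflections, we have on $[7T/8,T]$
$$\sup_y|\eta-\ti\eta|\le3\ea,\qquad w\le\ti w+C\ea^{1/2},\qquad
z\ge\ti z-C\ea^{1/2}.$$
The last two inequalities say that $|v|+\sa-\ti\sa\le C\ea^{1/2}$. Since
$\ea^{1/2}=T^{1-n/4}$ and $n$ is arbitrary, \ef{m1} and \ef{m3} follow. This proves
Theorem \ref{main}. $\Box$

\section{Proofs of Theorems \ref{sharp} and \ref{classical}}
\noindent{\bf Proof of Theorem \ref{sharp}}. Define $k$ by $ky=k_1\pi_1$. Every element
of $\Sigma$ other than $1$ exceeds $3/2$. Hence, for $N\ge1$,
\begin{equation}\label{first}
\eta_N=x_\infty+\lambda(t)\big(y+O(t^{-3/2})\big)\qquad{\rm in}\ \ C^1([-R,R]).
\end{equation}
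Now \ef{m1} gives \ef{s1}. It follows that $Y=(x-x_\infty)/\lambda+O(t^{-3/2})$ in the
gas, and then \ef{m3} and \ef{first} give \ef{s2}.

Let $\rho_N(\cdot,t)$ be the density of the image of $\mu$ under $\eta_N(\cdot,t)$. It
is H\"older continuous in $x$, uniformly for large $t$. On $[x_-,x_+]$ we have
$\ti\rho(x)=\rho_N(x-\phi)$. Thus \ef{m1} and \ef{m2} imply
$\|\rho-\rho_N\|_{L^1}=O(t^{-2})$ for large $N$. By weak continuity in time, this holds
for every large $t$. Since $\vs_+^\al\in W^{1,1}(\mathbb R)$, \ef{first} gives
$$\big\|\rho(\cdot,t)-\lambda^{-1}\vs_+^\al((\cdot-x_\infty)/\lambda)\big\|_{L^1}
=O(t^{-3/2}).$$
Dilations and translations of $\vs_+^\al$ are differentiable in $L^1$, with generators
of norms $\|(y\vs^\al)'\|_{L^1(\mathcal I)}$ and $2A^\al$, respectively. Relative to
$\bar\rho$, the dilation is $\lambda t^{-\ka}-1=(\ga\ka^2+o(1))t^{-1}\ln t$, and the
translation is $x_\infty t^{-\ka}$. This proves \ef{s3} and \ef{s4}. $\Box$

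\medskip
\noindent{\bf Proof of Theorem \ref{classical}}. (i) By \ef{m3} and reflection, it
suffices to prove $w>\ti w-t^{-n}$ for large $t$. Let $t_1$ be large, $\da=t_1^{-n}$ and
$\tau=\da^{n_1}$, where $n_1>4$ will depend only on $\ga$. Take $N$ so large that the
errors in Theorem \ref{main} are at most $\tau^4$ for $t\ge t_1$.

Suppose that $w\le\ti w-\da$ at a point $(x_1,t_1)$ of the gas, and mark the reference
state at this point by a star. By \ef{m3}, $\ti\sa_*\ge\da/3$, so its label is at
distance $\gtrsim\da^2$ from $\pm R$. Put $L=\sup(|u|+c)$ and
$$\mathcal Q=\{|x-x_1|\le2L\tau,\ \ t_1\le t\le t_1+\tau\}.$$
By \ef{m1}, $Y$ oscillates by $O(\tau)$ on $\mathcal Q$. Hence $\mathcal Q$ lies in the
gas, and $\ti u$ and $\ti\sa$ oscillate by $O(\tau^{1/2})$ on it.

Let $X'=u+c$ be the characteristic starting at $(x_1,t_1)$. Along it $dw/dt=-u$, so
$w\le\ti w_*-\da+C\tau$. By \ef{m3}, $\sa\le\ti\sa-\da/3$ along it. Consequently
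$r\le1$, and
$$\frac d{dt}\ti\eta(Y(X(t),t),t)=\ti u+cr\le\ti u_*+\theta\ti\sa_*-\theta\da/4 .$$
Using \ef{m1} again, we get
\begin{equation}\label{slow}
X(t_1+\tau)-x_1\le(\ti u_*+\theta\ti\sa_*-\theta\da/4)\tau+2\tau^4 .
\end{equation}

Take $G(\xi)=(\xi-\ti w_*+\da/8)_+^3$. The pair $(\mathsf e_G,\mathsf q_G)$ vanishes on
the characteristic. Its value at the starred state satisfies
$$\mathsf q_*\ge(\ti u_*+\theta\ti\sa_*-\theta\da/8)\,\mathsf e_*,\qquad
\mathsf e_*\gtrsim\da^{2\al}\cdot\da^3\cdot\da^{\al+1/2}\ge\da^{3\al+4}.$$
By \ef{m2} and H\"older's inequality, on each time slice of $\mathcal Q$ the pair
differs from $(\mathsf e_*,\mathsf q_*)$ by $O(\tau^{1+\beta})$ in $L^1$, for some
$\beta\in(0,1)$ depending only on $\ga$.

Equality holds in \ef{entropy} on $\mathcal Q$. Multiply it by a cutoff in $x$ that
falls linearly from $1$ at $x_1+L\tau$ to $0$ at $x_1+2L\tau$, and integrate over the
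part of $\mathcal Q$ to the right of the characteristic. The damping contributes
$O(\tau^2)$, and we obtain
$$\big(X(t_1+\tau)-x_1\big)\mathsf e_*=\tau\mathsf q_*+O(\tau^{1+\beta}).$$
If $\beta n_1>3\al+5$, this contradicts \ef{slow} for large $t_1$.

(ii) The solutions of \cite[Theorem 2.1]{LZ} are bounded and classical in the gas, and
$\rho$ vanishes continuously on their Lipschitz boundaries. They therefore satisfy
\ef{entropy} with equality. The estimates of that theorem, together with the bounds on
the ansatz used there, show that $\vs^{1/2}\eta_{yy}$ and $\pl_t^3\eta$ are bounded on
$\mathcal I\times[0,\infty)$. So for large $t$, $\phi_y$ has a bounded $C^{1/2}$
seminorm in $y$, and $\pl_t^3\phi$ is bounded. Interpolation with \ef{m1} gives
$$\sup_{\mathcal I}\big(|\phi_y|+|\phi_t|+|\phi_{tt}|\big)\lesssim t^{-n/3},$$
where $n$ is arbitrary. The formulas follow from $\rho(\eta,t)=\vs^\al/\eta_y$,
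$u(\eta,t)=\eta_t$ and \ef{ansatz}. $\Box$

\section{Appendix}
We first construct the ansatz. If $\eta=x_\infty+t^\ka Z(y,\tau)$ with $\tau=\ln t$,
then
$$t^{1-\ka}\mathcal N[\eta]=(\pl_\tau+\ka)Z+(\vs\pl_y-\ka y)Z_y^{-\ga}
+e^{-\tau}(\pl_\tau+\ka-1)(\pl_\tau+\ka)Z .$$
Insert $Z=y+\sum e^{-\nu\tau}P_\nu$ and expand $Z_y^{-\ga}$ by the binomial series. The
terms of order zero cancel. Since $\Sigma$ is closed under addition and its least
element is $1$, only exponents in $\Sigma$ occur. The coefficient of $e^{-\nu\tau}$ is
$$(\pl_\tau+\mathcal L+\ka-\nu)P_\nu-Q_\nu,$$
where $Q_\nu$ is a polynomial determined by the $P_{\nu'}$ with $\nu'\le\nu-1$.

On the $\pi_j$ component, the operator is $\pl_\tau+\nu_j-\nu$. On polynomials in
$\tau$ it is bijective if $\nu\ne\nu_j$. If $\nu=\nu_j$, it is surjective and its kernel
consists of the constants. Note that $\nu_0=\ka\notin\Sigma$. Hence all coefficients can
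be made to vanish successively, and the $k_j$ fix the only free constants. Taylor's
formula gives \ef{residual}, because the remaining exponents are strictly larger than
$N$. Since $Q_1=\ka(1-\ka)y=\ga\ka^2y$, we get the stated formula for $P_1$.

If ${\bf k}$ and ${\bf k}'$ agree whenever $\nu_j<b+\ka$, then their polynomials
$P_\nu$ agree for $\nu<b+\ka$. Their polynomials $Q_\nu$ therefore agree for
$\nu<b+\ka+1$, and this proves \ef{change}.

Finally we prove \ef{flux}. Write $\Gamma=cE-(p-\ti p)v$, and recall that
$v+\sa-\ti\sa\ge\da$. If $\rho\le\ti\rho$, then $v\ge\da$. Since $\rho c\gtrsim p$ for
bounded densities,
$$\Gamma\ge\tfrac12\rho c\da^2+(\ti p-p)\da\gtrsim\da^2\ti p
\gtrsim\da^3\ti\rho^{\,\ga+\theta}.$$
If $\rho>\ti\rho$, put $s=\ti\rho/\rho$. Completing the square gives
$$\Gamma=\frac{\rho c}2\Big(v-\frac{p-\ti p}{\rho c}\Big)^2+cp\,\chi(s),\qquad
\chi(s)=\al+s^\ga-\al\ga s^{\ga-1}-\frac{(1-s^\ga)^2}{2\ga}.$$
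Here $\chi(1)=0$ and
$$-\chi'(s)=\ga s^{\ga-2}(1-s)-s^{\ga-1}(1-s^\ga)\ge\ga s^{\ga-2}(1-s)^2,$$
so $\chi(s)\gtrsim(1-s)^3$. Both $\sa-\ti\sa$ and $(p-\ti p)/(\rho c)$ are at most
$C_0(1-s)$, for some constant $C_0$. If $1-s\ge\da/(4C_0)$, the second term of $\Gamma$
is $\gtrsim\da^3\rho^{\ga+\theta}$. Otherwise the first term is at least
$\rho c\da^2/8$. In both cases \ef{flux} follows. $\Box$

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, Large time asymptotics for the porous media equation, in
{\it Nonlinear Diffusion Equations and Their Equilibrium States I}, Springer, 1988.
\bibitem{Ba} G. I. Barenblatt, On some unsteady motions of a liquid and gas in a porous
medium, {\it Prikl. Mat. Mekh.} 16 (1952).
\bibitem{CCT} J. A. Carrillo, Y.-P. Choi and O. Tse, Convergence to equilibrium in
Wasserstein distance for damped Euler equations with interaction forces,
arXiv:1712.05923.
\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for
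moving-boundary 1-D compressible Euler equations in physical vacuum, {\it Comm. Pure
Appl. Math.} 64 (2011).
\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, {\it Arch.
Ration. Mech. Anal.} 70 (1979).
\bibitem{DCL} X. Ding, G.-Q. Chen and P. Luo, Convergence of the fractional step
Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics,
{\it Comm. Math. Phys.} 121 (1989).
\bibitem{Di} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws,
{\it Indiana Univ. Math. J.} 28 (1979).
\bibitem{GH} S. Geng and F. Huang, $L^1$-convergence rates to the Barenblatt solution
for the damped compressible Euler equations, {\it J. Differential Equations} 266 (2019).
\bibitem{Go} W. Golding, Unconditional regularity and trace results for the isentropic
Euler equations with $\ga=3$, arXiv:2207.05821.
\bibitem{HMP} F. Huang, P. Marcati and R. Pan, Convergence to the Barenblatt solution
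for the compressible Euler equations with damping and vacuum, {\it Arch. Ration. Mech.
Anal.} 176 (2005).
\bibitem{HP} F. Huang and R. Pan, Asymptotic behavior of the solutions to the damped
compressible Euler equations with vacuum, {\it J. Differential Equations} 220 (2006).
\bibitem{HPW} F. Huang, R. Pan and Z. Wang, $L^1$ convergence to the Barenblatt solution
for compressible Euler equations with damping, {\it Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{JM} J. Jang and N. Masmoudi, Well-posedness for compressible Euler equations
with physical vacuum singularity, {\it Comm. Pure Appl. Math.} 62 (2009).
\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis, Existence and stability of
entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and
Lagrangian coordinates, {\it Comm. Pure Appl. Math.} 49 (1996).
\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the
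isentropic gas dynamics and $p$-systems, {\it Comm. Math. Phys.} 163 (1994).
\bibitem{Liu} T.-P. Liu, Compressible flow with damping and vacuum, {\it Japan J.
Indust. Appl. Math.} 13 (1996), 25--32.
\bibitem{LX} J.-R. Luo and T.-J. Xiao, Sharper $L^1$-convergence rates of weak entropy
solutions to damped compressible Euler equations, arXiv:2408.13691.
\bibitem{LZ} T. Luo and H. Zeng, Global existence of smooth solutions and convergence to
Barenblatt solutions for the physical vacuum free boundary problem of compressible Euler
equations with damping, {\it Comm. Pure Appl. Math.} 69 (2016), 1354--1396;
arXiv:1407.6111.
\bibitem{Ts} N. Tsuge, Decay of solutions of isentropic gas dynamics for large data,
arXiv:2301.01022.
\bibitem{Va} J. L. V\'azquez, Asymptotic behaviour and propagation properties of the
one-dimensional flow of gas in a porous medium, {\it Trans. Amer. Math. Soc.} 277
(1983), 507--527.
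\bibitem{Z1} H. Zeng, Global solutions to the gas-vacuum interface problem of isentropic
compressible inviscid flows with damping in spherically symmetric motions and physical
vacuum, arXiv:1410.8471.
\bibitem{Z2} H. Zeng, Time-asymptotics of physical vacuum free boundaries for
compressible inviscid flows with damping, arXiv:2003.14072.
\bibitem{Z3} H. Zeng, Global existence and asymptotic equivalence to Barenblatt-type
solutions for the physical vacuum free boundary problem of damped compressible Euler
equations in M-D, arXiv:2511.03191.
\end{thebibliography}
\end{document}
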